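\documentclass[a4paper, twoside]{article}

\usepackage{amsmath,amsthm,amssymb,amsfonts,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{blank}[theorem]{}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calZ}{\mathcal{Z}}
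\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sinc}{sinc}

\begin{document}

\title{The $\mu$-ordinary primes for points on Shimura varieties of type $A_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove Serre's conjecture on ordinary primes, with a power saving, for every abelian variety whose Mumford-Tate group has only simple factors of type $A_1$. No condition is imposed on the signature or on the endomorphisms. Thus on a Shimura variety of Hodge type which is uniformized by a polydisc, every algebraic point reduces into the $\mu$-ordinary locus at a set of places of density one, after a finite extension of its field of definition. We deduce this from a finer statement on abelian varieties of $\GL_2$-type: the conjugate filtration modulo $p$ agrees with an arbitrary given line only for a sparse set of primes. The proof is a sieve on a large set of isogenous points, which is built from a Clifford algebra and which collapses modulo each of these primes.
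\end{abstract}

\tableofcontents

\section{Introduction}

Let $(G,X)$ be a Shimura datum of Hodge type. At a prime of good reduction the special fiber of the associated Shimura variety carries the Newton stratification and the Ekedahl-Oort stratification. Wortmann proved in \cite{Wo} that their maximal strata agree, and that this common stratum, the $\mu$-\emph{ordinary locus}, is open and dense. So if the prime is fixed and the point varies, $\mu$-ordinary behavior is the rule.

The same is expected if the point is fixed and the prime varies. A conjecture attributed to Serre predicts that an abelian variety over a number field has, after a finite extension of that field, ordinary reduction at a set of places of density one. This is known for elliptic curves (\cite{Se}) and abelian surfaces (\cite{Og}, see also \cite{Sa}). Noot (\cite{No}) and Pink (\cite{Pi}) proved it for classes of abelian varieties with small monodromy and no extra endomorphisms. Results in the presence of endomorphisms, under restrictions on the dimension, the endomorphism field or the signature, are due to Suh (\cite{Su}), Fit\'e (\cite{Fi}), Wang-Zhang (\cite{WZ}) and Cantoral-Farf\'an, Li, Mantovan, Pries and Tang (\cite{CLMPT}). For K3 surfaces see \cite{CL}.

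These results rest on comparing the size of a Frobenius trace with its divisibility by $p$. That comparison is lost when the trace lies in a field of large degree and is divisible by just one of the primes above $p$. Recently Wang, Yi and Zhang (\cite{WYZ}) used a determinant of Fourier coefficients to obtain a positive proportion of ordinary primes for Ramanujan's $\Delta$, another case in which the size of the trace is of no help.

We say that a reductive group $G$ is \emph{of type} $A_1$ if every simple factor of $G^{\mathrm{ad}}_{\bbC}$ is isomorphic to $\mathrm{PGL}_2$. For a Shimura datum this means that the components of $X$ are polydiscs. Our first main theorem settles the conjecture for all these data.

\begin{theorem}
\label{MainThm1}
Let $B$ be an abelian variety over a number field $K$ whose Mumford-Tate group is of type $A_1$. There are a finite extension $K'|K$ and $c>0$ such that $B$ has good ordinary reduction at all but $O(T^{1-c})$ of the places of $K'$ of norm at most $T$.

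In particular, if $(G,X)$ is of Hodge type and $G$ is of type $A_1$, then each algebraic point of the Shimura variety is defined over a number field in which it reduces into the $\mu$-ordinary locus at a set of places of density one.
\end{theorem}

The Ekedahl-Oort stratum of a point is governed by the position of the conjugate filtration relative to the Hodge filtration. We obtain Theorem \ref{MainThm1} by showing that the conjugate filtration avoids every fixed position, the Hodge filtration being one among them.

Let $A$ be an abelian variety over $K\subset\Qbar\subset\bbC$, and let $L\subseteq\End_K(A)\otimes\bbQ$ be a totally real or CM field of degree $\dim A$. The de Rham homology $H_1^{\mathrm{dR}}(A/\Qbar)$ is the sum of two-dimensional eigenspaces $\calH_\sigma$, one for each embedding $\sigma\colon L\to\Qbar$. Let $\Fil_\sigma\subseteq\calH_\sigma$ be the kernel of the projection to $\Lie A$, and fix $\sigma_0$ such that $\Fil_{\sigma_0}$ is a line. Let $v$ be a place of $K$ of degree one and of large norm, and let $w$ be a place of $\Qbar$ above $v$. The Frobenius endomorphism of the reduction $A_v$ acts with rank one on $\calH_{\sigma_0}$ modulo $w$. Its kernel $C_w$ is the \emph{conjugate line}.

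\begin{theorem}
\label{MainThm2}
Suppose that $A_{\Qbar}$ is not of CM type, and let $C\subset\calH_{\sigma_0}$ be any line defined over $\Qbar$. There is $c>0$ such that only $O(T^{1-c})$ places $v$ of degree one and norm at most $T$ have an extension $w$ with $C_w\equiv C \pmod w$.
\end{theorem}

Here no extension of $K$ is needed. The case $C=\Fil_{\sigma_0}$ shows, for example, that for a newform of weight two without complex multiplication, of any level and character, the coefficient $a_p$ is a unit at \emph{all} primes above $p$ for all but $O(T^{1-c})$ primes $p\le T$. The other lines are of interest already for a non-CM elliptic curve $y^2=f(x)$ over $\bbQ$. If $\alpha_p$ and $\beta_p$ are the coefficients of $x^{p-1}$ and $x^{p-2}$ in $f^{(p-1)/2}$, then for each $t\in\bbQ$ the congruence $\beta_p\equiv t\alpha_p\pmod p$ holds for only $O(T^{1-c})$ primes $p\le T$. This condition is not determined by the Frobenius polynomial.\\

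We outline the proof of Theorem \ref{MainThm2}. Let $F$ be the maximal totally real subfield of $L$, and let $r$ be the number of its real places at which the signature is $(1,1)$. Up to a scalar, the Frobenius of $A_v$ is a vector $\pi$ in the $\ell$-adic realizations of a quaternion algebra $D$ over $F$. We add to the quadratic space $D$ a definite space $\Lambda$ of large rank $N$, and let the Clifford algebra of $D\oplus\Lambda$ act on a power of $A$. The spin group then produces a set $\Sigma$ of about $T^{2rN}$ abelian varieties isogenous to this power, all of height $O(\log T)$.

In characteristic zero the rotations of $\Lambda$ are quasi-isogenies of the power of $A$. Modulo $v$ the same is true for the larger group of rotations of $\Lambda\oplus F\pi$, and for this reason $\Sigma$ has far fewer reductions than elements. The collapse persists if we equip the members of $\Sigma$ with de Rham vectors which are orthogonal to $\pi$ modulo $v$. There are always $2r$ such vectors, because Frobenius is inseparable. With their help $\Sigma$ is separated by forms of degree about $T$, and the product formula only gives the trivial bound for the number of primes. If $C_w\equiv C$, there is one more vector. It lowers the degree to $T^{1-c}$, and the theorem follows.

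The use of the product formula is modelled on Gallagher's larger sieve (\cite{Gal}) and on interpolation determinants (\cite{La}, \cite{BP}). Congruences between isogenous points are compared with heights in the Elkies-Murty bound for supersingular primes (\cite{El}) and in the work of Charles (\cite{Ch}). The Clifford construction is that of Kuga and Satake (\cite{KS}), and enlarging a quadratic space by a definite summand is a familiar device, see \cite{MP}. The Diophantine input is due to W\"ustholz (\cite{Wu}) and Gaudron (\cite{Gau}).

We do not prove Serre's conjecture in general. The construction needs that $XX^*$ is central for every $X\in D$, which is special to type $A_1$. In particular generic abelian threefolds are not covered.

Section \ref{FrobSec} collects what we need about $A$, and Section \ref{FamilySec} constructs the points. Sections \ref{RedSec} and \ref{InterpolSec} prove the collapse and the separation, and are independent of each other. The main theorems are deduced in Section \ref{ProofSec}.

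\section{General notations and conventions}

\begin{blank}
Heights $h(\cdot)$ are absolute and logarithmic. The constants in $\ll$, $\asymp$ and $O(\cdot)$ may depend on $A$, on $C$ and on all auxiliary choices, including the rank $N$. They do not depend on $T$, on the integer $n$ introduced later, or on the place under consideration. A prime $p$ is \emph{large} if it exceeds a constant of this kind. At large primes we use integral models of all fixed objects without comment.
\end{blank}

\begin{blank}
Throughout, $F$ is a totally real field of degree $g$ with ring of integers $\calO$. A quadratic form $Q$ has the bilinear form with $(x,x)=Q(x)$. For a lattice $\calN$ over $\calO$ or $\calO\otimes\bbZ_\ell$ we write $\calN^\vee$ for the dual lattice. We call $\calN$ integral if $\calN\subseteq\calN^\vee$, and then $\calN^\vee/\calN$ is its discriminant group. Clifford algebras are denoted by $\Cl$. For Witt's theorem, spinor norms and weak approximation we refer to \cite{OM}.
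\end{blank}

\begin{lemma}
\label{LatticeLem}
\begin{enumerate}[(i)]
\item The totally positive definite integral $\calO$-lattices of rank $s$ with $[\calN^\vee:\calN]\le\Delta$ fall into $O_{F,s}(\Delta^{s/2+1})$ isometry classes.
\item Let $\calN$ be an integral lattice in $V_1\perp V_2$, and let $\calN_i=\calN\cap V_i$. Then $\calN_1^\vee/\calN_1$ is a quotient of an extension of $\calN^\vee/\calN$ by a subgroup of $\calN_2^\vee/\calN_2$.
\item Let $\calN$ be a lattice over a completion of $\calO$ at an odd prime, which is the orthogonal sum of a unimodular lattice and an integral lattice of rank one. An element of $\Spin(\calN\otimes\bbQ)$ which stabilizes $\calN$ and acts trivially on $\calN^\vee/\calN$ lies in $\Cl(\calN)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By reduction theory (\cite{Hu}), $\calN$ has a free sublattice of bounded index with a Gram matrix $(a_{ij})$ of the following kind. There are powers of two $1\le t_1\le\dots\le t_s$ with $\prod t_i^g\ll\Delta$, such that all conjugates of $a_{ij}$ are $O(t_i)$ for $i\le j$. For given $t_i$ the number of matrices is
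\[
\ll\prod_i t_i^{g(s-i+1)}\le\prod_i t_i^{g(s+1)/2}\ll\Delta^{(s+1)/2},
\]
and there are $O((\log 2\Delta)^s)$ choices of the $t_i$.

(ii) As $\calN_1$ is primitive in $\calN$, projection to $V_1$ maps $\calN^\vee/(\calN_1\oplus\calN_2)$ onto $\calN_1^\vee/\calN_1$. Projection to $V_2$ embeds $\calN/(\calN_1\oplus\calN_2)$ into $\calN_2^\vee/\calN_2$.

(iii) Embed the summand of rank one primitively into a hyperbolic plane. This makes $\calN$ a primitive sublattice of a unimodular lattice $\calN'$. Extend the given rotation by the identity on $\calN^\perp$. It stabilizes $\calN'$, because $\calN'$ projects into $\calN^\vee$. The morphism of group schemes $\Spin(\calN')\to\SO(\calN')$ is finite, so our element lies in $\Cl(\calN')\cap\Cl(\calN\otimes\bbQ)=\Cl(\calN)$.
\end{proof}

\section{Abelian varieties of $\GL_2$-type}
\label{FrobSec}

\subsection{The quaternion algebra}
\label{QuatSubsec}

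Let $A$, $L$, $\sigma_0$ and $C$ be as in Theorem \ref{MainThm2}. After an isogeny the maximal order of $L$ acts on $A$. If $L$ is totally real, we tensor $A$ with the maximal order of $L(\sqrt{-1})$. This changes neither the spaces $\calH_\sigma$ nor the action of Frobenius on them. So we assume that $L$ is a CM field with maximal totally real subfield $F$. We fix a polarization over $K$ whose Rosati involution $*$ induces complex conjugation on $L$.

The space $H=H_1(A(\bbC),\bbQ)$ has dimension two over $L$. Let $J$ be its complex structure, and write its Riemann form as $\tr_{F/\bbQ}\psi$ with $\psi$ bilinear over $F$. For $X\in\End_L(H)$ put $X^\dagger=\tr_L(X)-X$. Then $X\mapsto(X^*)^\dagger$ is an $L$-antilinear ring automorphism of order two, so
\[
D:=\{X\in\End_L(H)\mid X^*=X^\dagger\}
\]
is a quaternion algebra over $F$. It carries the quadratic form $Q(X)=XX^\dagger=\det_L(X)$.

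Let $S$ be the set of real places $\tau$ of $F$ such that $\Fil_\sigma$ is a line for $\sigma|\tau$. Let $r=|S|$, and let $\tau_0\in S$ lie below $\sigma_0$. For $\tau\notin S$ the form $Q$ is positive definite on $D_\tau=D\otimes_{F,\tau}\bbR$, and the component $J_\tau$ lies in $L\otimes_{F,\tau}\bbR$. For $\tau\in S$ we have $J_\tau\in D_\tau\simeq M_2(\bbR)$. In this case $Q$ is positive on $\langle 1,J_\tau\rangle$ and negative on the orthogonal complement, which we call the \emph{negative plane}.

The definition of $D$ makes sense in every realization of $A$. For $\tau\in S$ choose $\sigma|\tau$, taking $\sigma_0$ above $\tau_0$. The $\tau$-component $\calD_\tau$ of the de Rham realization of $D$ is then $\End(\calH_\sigma)$, with $Q=\det$, and $\calD_\tau\otimes_{\Qbar}\bbC=D_\tau\otimes_{\bbR}\bbC$.

\begin{notation}
\label{ENot}
For $\tau\in S$ let $\Pi_\tau\subset\calD_\tau$ be the totally isotropic plane of all endomorphisms with image in $\Fil_\sigma$. Let $a_0\in\Pi_{\tau_0}$ be an element with kernel $C$. Put
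\[
E_{\tau_0}:=a_0^\perp\supset\Pi_{\tau_0},\qquad E_\tau:=\Pi_\tau\quad(\tau\in S,\ \tau\ne\tau_0).
\]
Let $a_1,\dots,a_m$, where $m=2r+1$, be the union of $\Qbar$-bases of the spaces $E_\tau$.
\end{notation}

The line $\Fil_\sigma$ is an eigenline of $J_\tau$. Hence complex conjugation on $D_\tau\otimes\bbC$ takes $\Pi_\tau$ to the plane attached to the other eigenline, and
\begin{equation}
\label{PiEq}
D_\tau\otimes\bbC=\Pi_{\tau,\bbC}\oplus\overline{\Pi_{\tau,\bbC}}.
\end{equation}

\subsection{The Frobenius line}

Let $v$ be a place of degree one above a large prime $p$, let $w|v$, and let $\Fr\in\End(A_v)$ be the Frobenius endomorphism. Its image on $\calH_\sigma$ modulo $w$ is $\Fil_\sigma$. We call $w$ \emph{critical} if $C_w\equiv C\pmod w$. We fix a free integral $\calO$-lattice $U\subset D$, with basis $u_1,\dots,u_4$.

\begin{lemma}
\label{FrobLem}
There is an invertible $\pi\in L\cdot\Fr$ with $\pi^*=\pi^\dagger$. The line $F\pi$ has the following properties.
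\begin{enumerate}[(i)]
\item For $\ell\ne p$ view $\pi$ as an element of $D\otimes\bbQ_\ell$ by specialization at $w$, and let $P_\ell=\pi^\perp\cap(U\otimes\bbZ_\ell)$. Then $\prod_{\ell\ne p}[P_\ell^\vee:P_\ell]\ll1$.
\item The module $F\pi\otimes\bbQ_p$ has a generator $\pi_p\in\End(A_v)\otimes\bbZ_p$ such that $Q(\pi_p)$ has valuation $0$ or $1$ at each prime above $p$, and generates an ideal of index $p^r$ in $\calO\otimes\bbZ_p$.
\item If $w$ is critical, then $(a_j,\pi_p)\equiv0\pmod w$ for $j=1,\dots,m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The characteristic polynomial of $\Fr$ over $L$ has coefficients in $L$. From $\Fr^*=p\,\Fr^{-1}$ we get $(\Fr^*)^\dagger=e\cdot\Fr$, where $e=p/\det_L\Fr$ satisfies $e\bar e=1$. By Hilbert's Theorem 90 we have $e=b/\bar b$ with $b\in L^\times$, and we put $\pi=b\,\Fr$.

(i) Conjugation by $\pi$ is conjugation by $\Fr$, so it preserves the order $(D\otimes\bbQ_\ell)\cap\End(T_\ell A)$. The normalizer of an order is compact modulo the center. So for each $\ell$ the space $\pi^\perp$ stays in a compact set of nondegenerate subspaces, and $[P_\ell^\vee:P_\ell]$ is bounded. Outside a fixed finite set of primes the order equals $U\otimes\bbZ_\ell\simeq M_2(\calO\otimes\bbZ_\ell)$. There $\pi$ is a central multiple of a unit, and $P_\ell$ is unimodular.

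(ii) For a prime $\mathfrak q|p$ of $L$, the valuation $d_{\mathfrak q}$ of $\det_L\Fr$ is the dimension of the $\mathfrak q$-part of $\Lie A_v$ over the residue field of $\mathfrak q$. We have $d_{\mathfrak q}+d_{\bar{\mathfrak q}}=2$. We solve $e=b/\bar b$ locally at each prime $\mathfrak p|p$ of $F$.

If $d_{\mathfrak q}=1$ for $\mathfrak q|\mathfrak p$, then $e$ is a unit. As $L$ is unramified at $p$, we can take $b$ to be a unit, and $Q(b\,\Fr)=b\bar b\,p$ has valuation one. These $\mathfrak p$ are the primes induced by $w$ through the embeddings $\tau\in S$, and their degrees add up to $r$.

If $(d_{\mathfrak q},d_{\bar{\mathfrak q}})=(0,2)$, then $A_v[\mathfrak q^\infty]$ is \'etale and $A_v[\bar{\mathfrak q}^\infty]$ is multiplicative. We can take $b$ with valuations $(0,-1)$, and $b\,\Fr$ is an automorphism of both groups.

(iii) For $\tau\in S$ the element $\pi_p$ acts on $\calH_\sigma$ modulo $w$ as a nonzero multiple of $\Fr$. So it reduces into $\Pi_\tau=\Pi_\tau^\perp$. If $w$ is critical, its $\tau_0$-component reduces to a multiple of $a_0$.
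\end{proof}

\subsection{A Diophantine estimate}

We use the following consequence of the analytic subgroup theorem \cite{Wu} and of the measure of linear independence in \cite{Gau}, which is linear in the height of the linear form.

\begin{theorem}[W\"ustholz, Gaudron]
\label{GaudronThm}
Let $\mathcal G$ be a connected commutative algebraic group over $\Qbar$. Let $u\in\Lie\mathcal G_{\bbC}$ satisfy $\exp(u)\in\mathcal G(\Qbar)$, and suppose that $u$ is not in the Lie algebra of a proper algebraic subgroup defined over $\Qbar$. For each $d$ there is $\kappa>0$ such that
\[
|\lambda(u)|\ge e^{-\kappa(1+h)}
\]
for every nonzero linear form $\lambda$ on $\Lie\mathcal G$ whose coefficients, in a fixed basis, have degree at most $d$ and height at most $h$.
\end{theorem}

Fix an $L$-basis $e_1,e_2$ of $H$. It gives \emph{Betti coordinates} on $\calH_{\sigma_0}\otimes\bbC$.

\begin{lemma}
\label{PeriodLem}
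Let $C'\subset\calH_{\sigma_0}$ be a line over $\Qbar$. For each $d$ there is $\kappa>0$ such that $C'$ has distance at least $e^{-\kappa(1+h)}$ from every point of $\bbP(\calH_{\sigma_0}\otimes\bbC)$ whose Betti coordinates are algebraic of degree at most $d$ and height at most $h$.
\end{lemma}

\begin{proof}
Let $\eta$ be a $\Qbar$-linear form on $H_1^{\mathrm{dR}}(A)$ which factors through $\calH_{\sigma_0}$ and has kernel $C'$ there. We have to bound $|\beta_1\eta(e_1)+\beta_2\eta(e_2)|$ from below for algebraic $(\beta_1,\beta_2)\ne0$.

Let $A'\subseteq A^2$ be the smallest abelian subvariety whose rational homology contains $u=(e_1,e_2)$, and let $\mathcal G$ be its universal vector extension. Then $\Lie\mathcal G=H_1^{\mathrm{dR}}(A')$, and $\exp(u)$ is a torsion point. No proper subgroup of $\mathcal G$ maps onto $A'$, so Theorem \ref{GaudronThm} applies to $u$.

It remains to see that $(\beta_1\eta,\beta_2\eta)$ is not zero on $H_1(A',\bbC)$. This space is stable under the Mumford-Tate group of $A$. So otherwise $\eta$ would vanish on the orbit of $\beta_1e_1+\beta_2e_2$ under that group. Since $A$ is not of CM type, the derived Mumford-Tate group is a nontrivial semisimple $\bbQ$-subgroup of $\Res_{F/\bbQ}\SL_1(D)$. It therefore projects onto each factor $\SL_2$ over $\bbC$, and acts irreducibly on $\calH_{\sigma_0}\otimes\bbC$. This is a contradiction.
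\end{proof}

By \eqref{PiEq} the vectors $a_0$ and $\bar a_0$ are independent. They span the complexification of a real plane $\calP\subset D_{\tau_0}$. Let $\rho_1,\rho_2$ be a basis of $\calP^\perp$. These are \emph{real} vectors which lie in $E_{\tau_0}\otimes\bbC$. For $\xi\in\Hom_{\calO}(U,\calO)$ we denote the extension of $\xi$ to $D_\tau\otimes\bbC$ by the same letter, and we fix a norm $|\cdot|_\tau$ on $\Hom(D_\tau,\bbR)$ for each real place $\tau$.

\begin{proposition}
\label{DiophProp}
There is $\nu\ge1$ such that, for all large $R$, the elements $\xi\in\Hom_{\calO}(U,\calO)$ with
\[
|\xi|_\tau\le R\ \text{ for all }\tau,\qquad |\xi(\rho_1)|,\ |\xi(\rho_2)|\le R^{-\nu}
\]
lie on one $F$-line.
\end{proposition}

\begin{proof}
Identify $D$ with its dual by means of $Q$. Then such a $\xi$ has distance $O(R^{-\nu})$ from $\calP$ in $D_{\tau_0}$. Suppose that $\xi$ and $\xi'$ are independent. Taking norms to $\bbQ$ gives $|\xi|_{\tau_0}\gg R^{1-g}$ and $|\xi\wedge\xi'|_{\tau_0}\gg R^{2-2g}$. So the plane $\calP'$ which they span has distance $O(R^{2g-1-\nu})$ from $\calP$. In Betti coordinates $\xi$ and $\xi'$ are matrices over $\sigma_0(L)$ of height $O(\log R)$.

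The endomorphisms $a_0$ and $\bar a_0$ have rank one and different images. Suppose first that their kernels also differ. Then $Q$ is nondegenerate on $\calP$, so one of the two isotropic lines of $\calP'_{\bbC}$ has distance $O(R^{2g-1-\nu})$ from $\bbC a_0$. The image of a generator of this line is equally close to $\Fil_{\sigma_0}$. Its Betti coordinates lie in a quadratic extension of $\sigma_0(L)$ and have height $O(\log R)$.

Suppose next that the kernels agree. Then all elements of $\calP$ kill $C$. So the kernel of the larger row of the matrix $\xi$ has distance $O(R^{g-1-\nu})$ from $C$.

In both cases Lemma \ref{PeriodLem} gives a contradiction if $\nu$ is large enough.
\end{proof}

Note that $\nu$ is fixed before the rank $N$ is chosen.

\section{A family of isogenous points}
\label{FamilySec}

\subsection{The Clifford construction}

\begin{construction}
\label{CliffConstr}
Let $N>20$, let $\Lambda=\calO^N$ with the sum of squares, and put
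\[
W_0:=U\perp\Lambda,\qquad W:=W_0\otimes\bbQ,\qquad M:=(H\oplus H)\otimes_F\Cl(\Lambda_F).
\]
Give $\Cl(\Lambda_F)$ the symmetric form for which the standard monomials are orthonormal. Left multiplication by an element of $\Lambda_F$ is then self-adjoint. Tensoring this form with $\psi\oplus\psi$ and taking the trace to $\bbQ$, we get a symplectic form on $M$. For $X\in D$ and $x\in\Lambda_F$ define
\begin{equation}
\label{cEq}
c(X+x):=\begin{pmatrix}0&X^\dagger\\X&0\end{pmatrix}\otimes1+\begin{pmatrix}1&0\\0&-1\end{pmatrix}\otimes x.
\end{equation}
This operator is $L$-linear and self-adjoint, and its square is $Q(X)+Q(x)$. So $\Cl(W)$ acts on $M$, and $\Spin(W)$ acts by symplectic automorphisms, with $\gamma c(y)\gamma^{-1}=c(\gamma y)$.

Fix a self-dual $\bbZ$-lattice $M_0\subset M$. With the complex structure induced by $J$ it defines a principally polarized abelian variety $Y_0$ over $\Qbar$, isogenous to $A^{2^{N+1}}$.
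\end{construction}

Let $\calA$ be the Siegel modular variety of dimension $\dim Y_0$ abelian varieties with principal polarization and level $3$ structure. Let $\calZ\to\calA$ be the vector bundle whose fiber at $Y$ is $\End(H_1^{\mathrm{dR}}(Y))^m$. We fix a locally closed immersion of $\calZ$ into a projective space over $\bbQ$. Let $\mathfrak S$ be the Siegel space of polarized complex structures on $M_{\bbR}$. There is a natural local isomorphism
\[
\tilde\calZ:=\mathfrak S\times\End(M_{\bbC})^m\longrightarrow\calZ(\bbC).
\]

Let $\iota_0\colon D\to W$ be the inclusion. We call an $F$-linear isometric embedding $\iota\colon D\to W$ \emph{admissible} if, for each $\tau\in S$, the projection of $\iota$ from the negative plane of $D_\tau$ to itself preserves orientation. (This projection is always invertible, since the complement of the negative plane in $W_\tau$ is positive definite.)

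Every admissible $\iota$ is of the form $\gamma\iota_0$ with $\gamma\in\Spin(W)(F)$. Indeed, Witt's theorem gives such an element of $\SO(W)(F)$. It lies in the identity component at each real place, so its spinor norm is totally positive. As $\Lambda_F$ represents all totally positive elements, we can make the spinor norm trivial by composing with two reflections in vectors of $\Lambda_F$.

For $\tau\in S$ choose orthogonal vectors $f_\tau,f'_\tau$ of norm $-1$ in the negative plane with $f_\tau f_\tau'=-J_\tau$. The $\tau$-component of the complex structure of $Y_0$ is $c(f_\tau)c(f'_\tau)$. Let $J_\iota$ be the complex structure on $M_{\bbR}$ with components $c(\iota f_\tau)c(\iota f'_\tau)$ for $\tau\in S$, and $J_\tau$ for $\tau\notin S$. If $\iota=\gamma\iota_0$, then $J_\iota=\gamma J_{\iota_0}\gamma^{-1}\in\mathfrak S$. We put
\[
\tilde z_\iota:=\big(J_\iota,\ c(\iota a_1),\dots,c(\iota a_m)\big)\in\tilde\calZ.
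\]
Let $z_\iota\in\calZ(\bbC)$ be its image and $Y_\iota$ the underlying abelian variety. The element $\gamma$ is a quasi-isogeny $Y_0\to Y_\iota$ which takes $c(a_j)$ to $c(\iota a_j)$. Therefore $z_\iota\in\calZ(\Qbar)$.

\subsection{Embeddings with a given denominator}

From now on $n$ is a large power of $2$. Let $I(n)$ be the set of admissible $\iota$ with $\iota(nU)\subseteq W_0$. Put $N'=N-20$. For $\iota\in I(n)$ and $1\le j\le N'$, let
\[
\xi_j(\iota)\in\Hom_{\calO}(U,\calO)
\]
be the composition of $n\iota$ with the $j$-th coordinate of $\Lambda$.

\begin{lemma}
\label{ManyLem}
There is a subset $I'(n)\subseteq I(n)$ with the following properties.
\begin{enumerate}[(i)]
\item $|I'(n)|\gg n^{4gN'-20g}$.
\item An element $\iota\in I'(n)$ is determined by the $\xi_j(\iota)$, and $|\xi_j(\iota)|_\tau\le n/2$ for all $j$ and $\tau$.
\item The $\iota\in I'(n)$ are bounded at all real places, uniformly in $n$. In particular the points $\tilde z_\iota$ lie in a fixed compact subset of $\tilde\calZ$.
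\end{enumerate}
\end{lemma}

\begin{proof}
Consider the endomorphism of $D\otimes\bbR$ which is $2$ on the negative planes and $0$ on their orthogonal complement. Approximate it by $\Phi\in\End_{\calO}(U)[1/2]$ so closely that $Q-Q\circ\Phi$ is totally positive definite and the orientation condition holds. Let $\Gamma_1$ be the Gram matrix of $Q-Q\circ\Phi$ in the basis $u_i$.

Let $x$ run through the $N'\times4$ matrices over $2\calO$ whose entries have all conjugates at most $\varepsilon n$ in size, for a small fixed $\varepsilon>0$. There are $\gg n^{4gN'}$ of them, and the symmetric matrix $x^tx$ takes $O(n^{20g})$ values. We keep those $x$ which give a most frequent value, and put $\Gamma=n^2\Gamma_1-x^tx$. For large $n$ this matrix is divisible by $4$ and totally positive definite, with minimum $\gg n^2$.

Over each $\bbZ_\ell$ the number $-1$ is a sum of four squares. So the sum of $20$ squares contains four orthogonal copies of the lattice with Gram matrix $\left(\begin{smallmatrix}0&2\\2&0\end{smallmatrix}\right)$, and it represents $\Gamma$ over every completion of $\calO$. By \cite{HKK}, a totally positive lattice of rank at least $2s+3$ represents every totally positive lattice of rank $s$ which it represents locally and whose minimum is large enough. Hence $\Gamma=b^tb$ for a $20\times4$ matrix $b$ over $\calO$, whose entries are necessarily $O(n)$.

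Fix $b$, and let $x_i$ and $b_i$ denote the columns of $x$ and $b$. Then $n\iota(u_i):=n\Phi(u_i)+(x_i,b_i)$ defines an element of $I(n)$ for each remaining $x$. These elements form the set $I'(n)$.
\end{proof}

\begin{lemma}
\label{HeightLem}
For $\iota\in I'(n)$ we have $h(z_\iota)\ll\log n$.
\end{lemma}

\begin{proof}
The $u\in\End_L(M)$ with $uc(X)=c(\iota X)u$ for all $X\in D$ are the solutions of a linear system of fixed size and of height $O(\log n)$. There is an invertible solution. So there is one in $\End(M_0)$ whose entries are bounded by a fixed power of $n$. It is an isogeny $u\colon Y_0\to Y_\iota$, and $c(\iota a_j)=uc(a_j)u^{-1}$. Both $\deg u$ and $\tr(u^*u)$ are at most $n^{O(1)}$. By the isogeny formula for the Faltings height and its comparison with Weil heights (\cite{Fa}), the point $Y_\iota\in\calA$ has height $O(\log n)$.

The bundle $H_1^{\mathrm{dR}}$ has a canonical extension to a toroidal compactification of the Siegel stack over $\bbZ$ (\cite{FC}, Chapters III and VI). At a finite place of semistable reduction it gives the integral de Rham realization of the uniformizing $1$-motive, a lattice which is functorial for isogenies. So the finite places contribute $O(1+\log\deg u)$ to the height of $uc(a_j)u^{-1}$.

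At each infinite place the Hodge norms of $u$ and $u^{-1}$ are $n^{O(1)}$, because the eigenvalues of $u^*u$ are totally positive algebraic integers of size $n^{O(1)}$. The Hodge metric has logarithmic singularities along the boundary. So replacing it by a continuous metric changes the total by $O(1+h(Y_\iota))$. Together these estimates bound the height of $z_\iota$ on a projective completion of $\calZ$. Heights from two immersions of a quasi-projective variety bound each other linearly.
\end{proof}

\section{Reduction at a critical place}
\label{RedSec}

\begin{proposition}
\label{CollapseProp}
Let $w$ be a critical place above a large prime $p\le T$. The points $z_\iota$, for $\iota\in I(n)$, are integral and unramified at $w$. The number of their distinct reductions is
\[
\ll\big(n^{6g}T^r\big)^{(N+3)/2}\,n^{120g^2}.
\]
\end{proposition}

\begin{proof}
We divide $I(n)$ into classes, in several steps, until all members of a class have the same reduction. Write $\calO_p=\calO\otimes\bbZ_p$.

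\medskip\noindent
\emph{Step 1: isogenies prime to $p$.}
For each $\iota$ we can choose $\gamma_\iota\in\Spin(W)(F)$ with $\iota=\gamma_\iota\iota_0$ which lies in $\Spin(W_0)(\calO_p)$. Indeed, $\iota$ and $\iota_0$ embed the unimodular lattice $U\otimes\bbZ_p$ into the unimodular lattice $W_0\otimes\bbZ_p$. By Witt's theorem over $\calO_p$, and after a correction by reflections in $\Lambda\otimes\bbZ_p$, they are conjugate under $\Spin(W_0)(\calO_p)$. Now apply weak approximation to the stabilizer $\Spin(\Lambda_F)$ of $\iota_0$.

Thus $\gamma_\iota\colon Y_0\to Y_\iota$ is a quasi-isogeny prime to $p$. This proves the first assertion. Put
\[
W_\iota:=\gamma_\iota^{-1}(W_0\otimes\hat\bbZ^p)\subset W\otimes\bbA_f^p.
\]
This lattice contains $nU$. In particular it contains $nP$, where $P=\prod_{\ell\ne p}P_\ell$ is as in Lemma \ref{FrobLem}.

\medskip\noindent
\emph{Step 2: a definite lattice.}
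Let $V=F\pi\perp\Lambda_F$. This space is totally positive definite, since $Q(\pi)=\pi\pi^*$. Formula \eqref{cEq} makes $\Cl(V)$ act on the reduction of $Y_0$ up to isogeny. On Tate modules this is the action given by the decomposition
\[
W\otimes\bbA_f^p=(V\otimes\bbA_f^p)\perp(P\otimes\bbQ).
\]
We let the orthogonal group of $V$ act trivially on the second summand.

Let $\calN_\iota\subset V$ be the $\calO$-lattice which is $W_\iota\cap(V\otimes\bbA_f^p)$ away from $p$, and $\calN_p:=\calO_p\pi_p\perp(\Lambda\otimes\bbZ_p)$ at $p$. The lattice $nP$ has rank three, and its discriminant group has order $O(n^{6g})$ by Lemma \ref{FrobLem}(i). The discriminant group of $W_0$ is that of $U$. So Lemma \ref{LatticeLem}(ii) shows that the prime-to-$p$ part of $\calN_\iota^\vee/\calN_\iota$ has order $O(n^{6g})$ and is generated by $7g$ elements. The $p$-part has order $p^r$. By Lemma \ref{LatticeLem}(i) the $\calN_\iota$ fall into
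\[
O\big((n^{6g}T^r)^{(N+3)/2}\big)
\]
isometry classes.

Restrict to one class, with a member $\iota_1$. Choose isometries $\delta_\iota$ of $V$ with $\delta_\iota\calN_\iota=\calN_{\iota_1}$. They stabilize $\calN_p$. The integral lattice $\delta_\iota W_\iota$ contains the fixed lattice $(\calN_{\iota_1}\otimes\hat\bbZ^p)\perp nP$. So it corresponds to a subgroup of an abelian group of order $O(n^{12g})$ with $10g$ generators. There are $O(n^{120g^2})$ such subgroups. After subdividing, we may assume that $\delta_\iota W_\iota$ does not depend on $\iota$. All further subdivisions will have a bounded number of parts.

\medskip\noindent
\emph{Step 3: lifting to the spin group.}
For $\iota,\iota'$ in our class, the element $\gamma_{\iota'}\delta_{\iota'}^{-1}\delta_\iota\gamma_\iota^{-1}$ stabilizes $W_0\otimes\hat\bbZ^p$. Hence the spinor norm of $\delta_{\iota'}^{-1}\delta_\iota$ has even valuation outside $p$ and a fixed finite set of primes. This leaves a bounded number of square classes. The group $\calN_p^\vee/\calN_p$ has at most $2^g$ isometries.

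We subdivide according to the determinant of $\delta_\iota$, its spinor norm, and its action on $\calN_p^\vee/\calN_p$. Then we choose a member $\iota_2$ of the class and replace $\delta_\iota$ by $\delta_{\iota_2}^{-1}\delta_\iota$. Now $\delta_\iota W_\iota=W_{\iota_2}$, and $\delta_\iota$ lifts to an element $\tilde\delta_\iota\in\Spin(V)(F)$. By Lemma \ref{LatticeLem}(iii), $\tilde\delta_\iota$ and its inverse lie in the even part of $\Cl(\calN_p)$. So $\tilde\delta_\iota$ is a quasi-isogeny prime to $p$ of the reduction of $Y_0$, and it preserves the polarization.

The element $k_\iota:=\gamma_{\iota_2}\tilde\delta_\iota\gamma_\iota^{-1}$ lies in the stabilizer $\calK$ of $W_0\otimes\hat\bbZ^p$ in $\Spin(W)(F\otimes\bbA_f^p)$. Let $\calK'\subseteq\calK$ be the subgroup which stabilizes $M_0\otimes\hat\bbZ^p$ and acts trivially on $M_0/3M_0$. Its index is bounded independently of $p$, because $\Cl(W_0)\otimes\bbZ_\ell$ preserves $M_0\otimes\bbZ_\ell$ for almost all $\ell$. We subdivide a last time, according to the coset $k_\iota\calK'$.

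\medskip\noindent
\emph{Step 4: the reductions agree.}
Let $\iota$ and $\iota'$ lie in the same class. Then
\[
f:=\gamma_{\iota'}\,\tilde\delta_{\iota'}^{-1}\tilde\delta_\iota\,\gamma_\iota^{-1}
\]
is a quasi-isogeny prime to $p$ from the reduction of $Y_\iota$ to that of $Y_{\iota'}$, which respects the polarizations. On Tate modules it is $k_{\iota'}^{-1}k_\iota\in\calK'$. So $f$ is an isomorphism, and it respects the level structures.

The operator $c(a_j)$ anticommutes with $c(\Lambda)$. Since $w$ is critical, Lemma \ref{FrobLem}(iii) shows that it also anticommutes with $c(\pi_p)$ modulo $w$. Hence modulo $w$ it commutes with the even part of $\Cl(\calN_p)$. It follows that $f$ takes the reduction of $c(\iota a_j)=\gamma_\iota c(a_j)\gamma_\iota^{-1}$ to that of $c(\iota'a_j)$. So $z_\iota\equiv z_{\iota'}\pmod w$.
\end{proof}

\section{Interpolation}
\label{InterpolSec}

Let $\nu$ be as in Proposition \ref{DiophProp}, and put $\theta:=1/(3\nu+6)$. This number does not depend on $N$.

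\begin{proposition}
\label{InterpolProp}
There are a subset $\Sigma\subseteq I'(n)$ with $|\Sigma|\gg|I'(n)|$ and an integer
\[
k\ll n^{2g(1-\theta)/r}\log n
\]
such that the points $z_\iota$, for $\iota\in\Sigma$, impose $|\Sigma|$ independent conditions on forms of degree $k$.
\end{proposition}

We will construct holomorphic functions which peak at the points $\tilde z_\iota$, and then approximate them by polynomials.

\begin{notation}
For $\tau\in S$ choose a basis of $\Pi_\tau$. By \eqref{PiEq}, evaluation on this basis is an $\bbR$-linear isomorphism $\Hom(D_\tau,\bbR)\simeq\bbC^2$. For $\xi\in\Hom_{\calO}(U,\calO)$ let $\xi_\tau\in\bbC^2$ be the resulting vector. We write $\langle\xi,\xi'\rangle$ and $\|\xi\|$ for the standard hermitian product (linear in $\xi$) and the norm of $(\xi_\tau)_{\tau\in S}\in\bbC^{2r}$. Put
\[
\delta:=n^{1-g/r},\qquad R:=(n/\delta)^\theta,\qquad\eta:=\delta R^{-3\nu-1}.
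\]
Let $\mathcal B$ be the set of $\xi$ with $|\xi|_\tau\le n$ for all real places $\tau$.
\end{notation}

Since $\delta^rn^{g-r}=1$, taking the norm of a nonzero coordinate shows that there is a constant $c_0>0$ with
\begin{equation}
\label{LiouvilleEq}
\max_{\tau\in S}\|\xi_\tau\|\ge2c_0\delta\qquad\text{for }0\ne\xi\in\mathcal B.
\end{equation}
For the same reason Dirichlet's theorem gives a unit of $\calO$ whose conjugates have size $\asymp\delta^{-1}$ on $S$ and $\asymp n^{-1}$ outside $S$. Multiply by this unit, and apply Proposition \ref{DiophProp} with a constant multiple of $R^3$ in place of $R$. For large $n$ we find a nonzero $\xi^0$ such that
\begin{equation}
\label{ClusterEq}
\xi\in\mathcal B,\quad\|\xi\|\le R^3\delta,\quad|\xi(\rho_1)|,|\xi(\rho_2)|\le2\eta\qquad\Longrightarrow\qquad\xi\in F\xi^0.
\end{equation}
For $\tau\in S$ let $\lambda_\tau$ be the $\bbC$-linear form of norm one on $\bbC^2$ with $\lambda_\tau(\xi^0_\tau)=\|\xi^0_\tau\|$. If $\xi\in F\xi^0$, then $\lambda_\tau(\xi_\tau)$ is real and has absolute value $\|\xi_\tau\|$.

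Let $\sinc t=(\sin t)/t$. We have $|\sinc t|\le e^{|t|}$ on $\bbC$ and $|\sinc t|\le\min(1,1/|t|)$ on $\bbR$. Define
\[
\phi(\xi):=\prod_{\tau\in S}\sinc\Big(\frac{\lambda_\tau(\xi_\tau)}{c_0\delta}\Big)\cdot\prod_{i=1,2}\sinc\Big(\frac{\xi(\rho_i)}{\eta}\Big)^{\lceil R^3\rceil}.
\]

\begin{lemma}
\label{PeakLem}
For large $n$ and $0\ne\xi\in\mathcal B$ we have
\[
|\phi(\xi)|\exp\Big(-\frac{\|\xi\|^2}{2R^2\delta^2}\Big)\le\frac12.
\]
\end{lemma}

\begin{proof}
Let $s=\|\xi\|/\delta$ and $c_1=r/c_0$. The first product in $\phi$ and the exponential together are at most $\exp(c_1s-s^2/2R^2)$. The second product is at most $1$, because the numbers $\xi(\rho_i)$ are real. This settles the case $s\ge R^3$.

If $|\xi(\rho_i)|\ge2\eta$ for some $i$, then the whole expression is at most $\exp(c_1^2R^2/2)\cdot2^{-R^3}$, which is small.

In the remaining case $\xi\in F\xi^0$ by \eqref{ClusterEq}. Then all arguments of $\sinc$ are real, and by \eqref{LiouvilleEq} one of them has absolute value at least $2$.
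\end{proof}

\begin{proof}[Proof of Proposition \ref{InterpolProp}]
Let $q\asymp\log n$ be an integer with $2^q>4|I'(n)|$, and put
\[
k_0:=q\,(n/\delta)^2R^{-2}=q\,n^{2g(1-\theta)/r}.
\]
The map $c\colon W\otimes\bbC\to\End(M_{\bbC})$ is injective. So for $a\in E_\tau\otimes\bbC$ and $j\le N'$ there is a fixed linear form on $\End(M_{\bbC})^m$ whose value at $\tilde z_\iota$ is $\xi_j(\iota)(a)/n$ for all $\iota$. This applies to the bases of the $\Pi_\tau$, and also to $\rho_1$ and $\rho_2$. (It is here that the extra vector in $E_{\tau_0}$ is used.) Hence for $\iota'\in I'(n)$ the formula
\[
f_{\iota'}(\tilde z_\iota)=\prod_{j=1}^{N'}\left(\exp\Big(\frac{\langle\xi_j(\iota),\xi_j(\iota')\rangle}{R^2\delta^2}\Big)\,\phi\big(\xi_j(\iota)-\xi_j(\iota')\big)\right)^q
\]
extends, by means of these linear forms, to a holomorphic function $f_{\iota'}$ on $\tilde\calZ$. On any fixed compact set we have
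\[
\log^+|f_{\iota'}|\ll q\Big(\frac{n^2}{R^2\delta^2}+\frac n\delta+R^{3\nu+4}\,\frac n\delta\Big)\ll k_0,
\]
since $R^{3\nu+6}=n/\delta$.

Put $t_\iota=\exp\big(-q\sum_j\|\xi_j(\iota)\|^2/2R^2\delta^2\big)\le1$. The matrix $\big(t_\iota t_{\iota'}f_{\iota'}(\tilde z_\iota)\big)$ has diagonal entries $1$. By Lemma \ref{ManyLem}(ii) and Lemma \ref{PeakLem}, its other entries have absolute value at most $2^{-q}$.

Every point of $\tilde\calZ$ has local coordinates which are quotients of linear forms on the ambient projective space, with a common denominator. Cover the compact set of Lemma \ref{ManyLem}(iii) by finitely many polydiscs in such coordinates, so small that the closed polydiscs of twice the radius still lie in the charts. One of them contains $\tilde z_\iota$ for all $\iota$ in a subset $\Sigma$ with $|\Sigma|\gg|I'(n)|$.

By Cauchy's estimates there is $k\ll k_0$ such that, on this polydisc, each $f_{\iota'}$ differs from its Taylor polynomial of degree $k$ by at most $2^{-q}$. Replace the $f_{\iota'}$ by these polynomials. The submatrix indexed by $\Sigma$ then differs from the identity by at most $2^{1-q}$ in each entry, so it is invertible. The Taylor polynomials are forms of degree $k$ divided by a common denominator, and the claim follows.
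\end{proof}

\section{Proofs of the main theorems}
\label{ProofSec}

\subsection{The conjugate line}

\begin{proof}[Proof of Theorem \ref{MainThm2}]
Let $n$ be a power of $2$ with $n^{2g/r}\asymp T^{1+\theta}$, and let $\Sigma$ and $k$ be as in Proposition \ref{InterpolProp}. Then
\[
k\ll T^{1-\theta^2}\log T.
\]
Let $w$ be a critical place above a large prime $p\le T$. By Lemma \ref{ManyLem}(i) and Proposition \ref{CollapseProp}, the quotient of $|\Sigma|$ by the number of reductions at $w$ is
\[
\gg\Big(\frac{n^{4g}}{n^{3g}T^{r/2}}\Big)^{N}T^{-c_2}\asymp T^{r\theta N/2-c_2},
\]
where $c_2$ depends only on $g$. As $\theta$ does not depend on $N$, we can now fix $N$ so that this exponent is positive. Then for large $T$ the points $z_\iota$, for $\iota\in\Sigma$, have at most $|\Sigma|/2$ reductions at every such $w$.

Choose homogeneous coordinates for these points. By Proposition \ref{InterpolProp} there are $|\Sigma|$ monomials of degree $k$ whose values at the points form a matrix with determinant $\Delta\ne0$. For a place $u$ of $\Qbar$ put
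\[
\|\Delta\|_u:=|\Delta|_u\cdot\prod_{\iota\in\Sigma}\|z_\iota\|_u^{-k},
\]
using the maximum norm of the coordinates. This does not depend on their scaling. It is at most $1$ at finite places, and at most $|\Sigma|!$ at infinite places.

At a critical place $w$ the points are unramified, so points with the same reduction are congruent modulo $p$. Normalize a common unit coordinate of such points to $1$ and subtract the corresponding rows. This gives $\|\Delta\|_w\le|p|_w^{|\Sigma|/2}$.

Let $K_1$ be a finite extension of $K$ which contains $\sigma_0(L)$ and over which $C$ is defined. Whether $w$ is critical depends only on its restriction to $K_1$. So each place $v$ counted in the theorem gives critical places of total weight at least $1/[K_1:\bbQ]$ among the places above $p$. The product formula and Lemma \ref{HeightLem} now yield
\[
\frac{|\Sigma|}{2[K_1:\bbQ]}\sum_v\log p\ \le\ k\sum_{\iota\in\Sigma}h(z_\iota)+\log|\Sigma|!\ \ll\ |\Sigma|\,k\log T,
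\]
where $v$ runs through these places, apart from boundedly many. Hence their number is $O\big(T^{1-\theta^2}(\log T)^2\big)$.
\end{proof}

\begin{corollary}
\label{OrdCor}
An abelian variety $A$ as in Theorem \ref{MainThm2} has good ordinary reduction at all but $O(T^{1-c})$ places of $K$ of norm at most $T$, for some $c>0$.
\end{corollary}

\begin{proof}
There are $O(T^{1/2})$ places of degree greater than one. At a place $v$ of degree one and large norm, $A_v$ is ordinary if and only if $\Fr$ is injective on its image in de Rham homology, that is, on each $\Fil_\sigma$ modulo $w$. This is automatic if $\Fil_\sigma$ is $0$ or $\calH_\sigma$. If $\Fil_\sigma$ is a line, it says that the conjugate line differs from $\Fil_\sigma$. Apply Theorem \ref{MainThm2} to each of these $\sigma$, with $C=\Fil_\sigma$.
\end{proof}

\subsection{The $\mu$-ordinary locus}

\begin{proof}[Proof of Theorem \ref{MainThm1}]
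Let $G$ be the Mumford-Tate group of $B$. Each $\bbQ$-simple factor $G_i$ of $G^{\mathrm{ad}}$ has the form $\Res_{F/\bbQ}(D^\times/F^\times)$, for a quaternion algebra $D$ over a totally real field $F$. Let $S$ be the set of real places which split $D$, and let $r_i=|S|\ge1$. At $\tau\in S$ the Hodge structure on $\Lie G_i$ is given by conjugation with $\bbR[J_\tau]^\times$, for some $J_\tau\in D_\tau$ with $J_\tau^2=-1$.

We attach to $G_i$ an abelian variety of $\GL_2$-type, following (\cite{De1}, \S6). Choose a CM quadratic extension $L\subset D$ of $F$, and let $L$ act on $H=D$ from the right. Give $H_{\bbR}$ the complex structure which is left multiplication by $J_\tau$ for $\tau\in S$, and right multiplication by a square root of $-1$ in $L\otimes_{F,\tau}\bbR$ for $\tau\notin S$. It is polarized by $(x,y)\mapsto\tr_{D/\bbQ}(x\beta y^\dagger)$, for a totally imaginary $\beta\in L$ with suitable signs.

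We obtain an abelian variety $A_i$ with an action of $L$, where $[L:\bbQ]=\dim A_i$. The Hodge structure $\Lie G_i$ is isomorphic to the trace zero part of $D\subset\End(H)$. The Mumford-Tate group of $A_i$ maps onto $G_i$, so $A_i$ is not of CM type. Further, $A_i$ is defined over $\Qbar$. Indeed, $A_i$ and $B$ give the same point on a Shimura variety for $G_i$, and the map from a Shimura variety to its adjoint is finite and defined over $\Qbar$.

Hodge classes on abelian varieties are absolute Hodge classes (\cite{De2}). So there is a finite extension $K'$ of $K$, over which the $A_i$ and their endomorphisms are defined, such that the above isomorphisms of Hodge structures are Galois equivariant in all $p$-adic realizations. We also assume that $K'$ contains the reflex field, and that $B$ defines a $K'$-point of a Shimura variety for $G$.

By Corollary \ref{OrdCor} it suffices to consider a place $v$ of $K'$ of degree one, above a large prime $p$, at which all $A_i$ are ordinary. The crystalline representation $\Lie G_i\otimes\bbQ_p$ is a direct summand of $\End(V_pA_i)$. So its Newton and Hodge polygons agree, and the sum of its positive slopes is $r_i$.

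Let $\mu$ be the dominant Hodge cocharacter, and let $2\rho$ be the sum of the positive roots of $G$. The reduction of $B$ at $v$ lies in a Newton stratum indexed by an element of $B(G,\mu)$ (\cite{Wo}, Section 5.2, based on \cite{Ki}). Let $\nu_v$ be its Newton point. Since $v$ has degree one and $K'$ contains the reflex field, $\mu$ equals its Galois average at $v$. So $\mu-\nu_v$ is a nonnegative combination of positive coroots. On the other hand, we have just seen that
\[
\langle2\rho,\nu_v\rangle=\sum_ir_i=\langle2\rho,\mu\rangle.
\]
Therefore $\nu_v=\mu$. So the slopes of $B$ at $v$ are $0$ and $1$, which proves the first assertion.

Finally, consider an algebraic point on a Shimura variety of Hodge type whose group is of type $A_1$. Its Mumford-Tate group is a reductive subgroup of that group, so it is again of type $A_1$. A point of the special fiber whose abelian variety is ordinary lies in the $\mu$-ordinary locus. The second assertion follows.
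\end{proof}

\begin{thebibliography}{CLMPT}

\bibitem[BP]{BP} E. Bombieri, J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem[CL]{CL} T. Can, Y. Lin, \emph{Density of $\mu$-ordinary primes for K3 surfaces}, arXiv:2609.34093.

\bibitem[CLMPT]{CLMPT} V. Cantoral-Farf\'an, W. Li, E. Mantovan, R. Pries, Y. Tang, \emph{Positive density of primes of ordinary reduction for abelian varieties of simple signature}, preprint.

\bibitem[Ch]{Ch} F. Charles, \emph{Exceptional isogenies between reductions of pairs of elliptic curves}, Duke Math. J. 167 (2018).

\bibitem[De1]{De1} P. Deligne, \emph{Travaux de Shimura}, S\'eminaire Bourbaki, Exp. 389 (1971).

\bibitem[De2]{De2} P. Deligne, \emph{Hodge cycles on abelian varieties}, in: Lecture Notes in Math. 900, Springer, 1982.

\bibitem[El]{El} N. Elkies, \emph{Distribution of supersingular primes}, Ast\'erisque 198--200 (1991).

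\bibitem[Fa]{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fi]{Fi} F. Fit\'e, \emph{Ordinary primes for some varieties with extra endomorphisms}, Publ. Mat. 68 (2024).

\bibitem[Gal]{Gal} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971).

\bibitem[Gau]{Gau} \'E. Gaudron, \emph{Mesures d'ind\'ependance lin\'eaire de logarithmes dans un groupe alg\'ebrique commutatif}, Invent. Math. 162 (2005).

\bibitem[HKK]{HKK} J. S. Hsia, Y. Kitaoka, M. Kneser, \emph{Representations of positive definite quadratic forms}, J. Reine Angew. Math. 301 (1978).

\bibitem[Hu]{Hu} P. Humbert, \emph{Th\'eorie de la r\'eduction des formes quadratiques d\'efinies positives dans un corps alg\'ebrique $K$ fini}, Comment. Math. Helv. 12 (1940).

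\bibitem[Ki]{Ki} M. Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[KS]{KS} M. Kuga, I. Satake, \emph{Abelian varieties attached to polarized $K_3$-surfaces}, Math. Ann. 169 (1967).

\bibitem[La]{La} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque 198--200 (1991).

\bibitem[MP]{MP} K. Madapusi Pera, \emph{Integral canonical models for spin Shimura varieties}, Compos. Math. 152 (2016).

\bibitem[No]{No} R. Noot, \emph{Abelian varieties---Galois representation and properties of ordinary reduction}, Compos. Math. 97 (1995).

\bibitem[Og]{Og} A. Ogus, \emph{Hodge cycles and crystalline cohomology}, in: Lecture Notes in Math. 900, Springer, 1982.

\bibitem[OM]{OM} O. T. O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.

\bibitem[Pi]{Pi} R. Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford-Tate conjecture}, J. Reine Angew. Math. 495 (1998).

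\bibitem[Sa]{Sa} W. Sawin, \emph{Ordinary primes for abelian surfaces}, C. R. Math. Acad. Sci. Paris 354 (2016).

\bibitem[Se]{Se} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[Su]{Su} J. Suh, \emph{Ordinary primes in Hilbert modular varieties}, Compos. Math. 156 (2020).

\bibitem[WYZ]{WYZ} H. Wang, S. Yi, B. Zhang, \emph{A positive proportion of primes are ordinary for Ramanujan's discriminant}, arXiv:2612.16169.

\bibitem[WZ]{WZ} T. Wang, P. Zhang, \emph{Ordinary primes for $\GL_2$-type abelian varieties and weight $2$ modular forms}, preprint.

\bibitem[Wo]{Wo} D. Wortmann, \emph{The $\mu$-ordinary locus for Shimura varieties of Hodge type}, arXiv preprint, 2013.

\bibitem[W\"u]{Wu} G. W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. 129 (1989).

\end{thebibliography}

\end{document}
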